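# Spines of minimal dimension for the Teichmüller spaces of all surfaces of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Teichmüller space of every hyperbolic surface of finite type, orientable or not, has a cocompact spine that is equivariant under the full mapping class group and has dimension equal to the virtual cohomological dimension. In particular, the proper geometric dimension of the mapping class group of every non-orientable surface equals its virtual cohomological dimension. This settles the five remaining cases. A main tool is a general existence theorem for spines in manifold models for proper actions.

## 1. Introduction

Let $\Sigma$ be a closed connected surface $\bar\Sigma$ with $n\ge0$ points removed. We write $\Sigma=S_{g,n}$ if it is orientable of genus $g$, and $\Sigma=N_{g,n}$ if it is non-orientable of genus $g$. Let $\mathrm{Mod}(\Sigma)$ be the group of isotopy classes of **all** homeomorphisms of $\Sigma$. These may permute punctures and reverse orientation. Put $\mathcal N_{g,n}=\mathrm{Mod}(N_{g,n})$, and omit $n$ when it is zero.

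For $\chi(\Sigma)<0$, Harer [Ha] and Ivanov [Iv] proved
$$
\operatorname{vcd}\mathrm{Mod}(\Sigma)=\begin{cases}n-3&\text{if }\bar\Sigma\text{ is a sphere},\\-2\chi(\bar\Sigma)-1&\text{if }n=0,\\ n-2\chi(\bar\Sigma)&\text{otherwise.}\end{cases}\tag{1}
$$

A *model for* $\underline EG$ is a proper $G$-CW complex in which every finite subgroup has contractible fixed set. The least dimension of a model is $\underline{\mathrm{gd}}\,G$, and $\underline{\mathrm{cd}}\,G$ denotes the corresponding Bredon cohomological dimension.

We say that a $G$-space *deforms onto* a subspace if that subspace is an equivariant strong deformation retract. A *spine* is such a retract which is cocompact and equivariantly triangulable. A spine of a model is again a model, so its dimension is at least $\operatorname{vcd}G$.

### Previous results

Aramayona and Martínez-Pérez [AM] proved $\underline{\mathrm{gd}}=\operatorname{vcd}$ for the orientation-preserving mapping class groups of closed orientable surfaces. Colin, Jiménez Rolland, León Álvarez and Sánchez Saldaña extended this to punctured orientable surfaces [CJLS2].

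Hidber, Sánchez Saldaña and Trujillo-Negrete [HST] proved the equality for $\mathcal N_g$ with $g\ne4,5$. The main theorem of [CJLS1] proves it for $\mathcal N_{g,n}$ with $n\ge1$ and $(g,n)\neq(1,4),(1,5),(2,2)$.

These results give abstract models. Less is known about spines of minimal dimension inside the Teichmüller space $\mathcal T(\Sigma)$. They exist for pure mapping class groups of punctured orientable surfaces [Ha] and for once-punctured non-orientable surfaces [CJLS3]. For closed orientable surfaces their existence is a question of Bridson and Vogtmann [BV], and Irmer's preprint [Ir] presents a positive answer. For closed non-orientable surfaces the question is raised in [HST].

### New results

**Theorem A.** *If $\chi(\Sigma)<0$, then $\mathcal T(\Sigma)$ has a $\mathrm{Mod}(\Sigma)$-equivariant spine of dimension $\operatorname{vcd}\mathrm{Mod}(\Sigma)$. Consequently, for all $g\ge1$ and $n\ge0$,*
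$$\underline{\mathrm{gd}}\,\mathcal N_{g,n}=\underline{\mathrm{cd}}\,\mathcal N_{g,n}=\operatorname{vcd}\mathcal N_{g,n},$$
*and this dimension is attained by a cocompact model.*

When $\chi(N_{g,n})\ge0$ the group is finite, so the second statement is trivial there. The five new values of $\underline{\mathrm{gd}}$ are:

| | $\mathcal N_{1,4}$ | $\mathcal N_{1,5}$ | $\mathcal N_{2,2}$ | $\mathcal N_4$ | $\mathcal N_5$ |
|---|---|---|---|---|---|
| Range in [CJLS1], [HST] | 2–5 | 3–5 | 2–3 | 3–6 | 5–6 |
| Theorem A | 2 | 3 | 2 | 3 | 5 |

Thus Theorem A removes every exception from the main theorems of [CJLS1] and [HST]. It also realizes the models inside Teichmüller space, and it covers the full extended groups of orientable surfaces. We claim no priority for the spine cases listed above, although our proof is independent of them.

The passage from abstract models to spines rests on the following general theorem.

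**Theorem B.** *Let a virtually torsion-free group $G$ act smoothly, properly and cocompactly on a manifold $X$, possibly with boundary, which is a model for $\underline EG$. Then $X$ has a spine of dimension at most $\max\{3,\underline{\mathrm{cd}}\,G\}$.*

**Corollary C.** *Let $\Gamma$ be an arithmetic subgroup of a connected semisimple $\mathbb Q$-group, with $\operatorname{vcd}\Gamma\ge3$. Then the associated symmetric space has a $\Gamma$-equivariant spine of dimension $\operatorname{vcd}\Gamma$.*

*Proof.* Raghunathan [Ra] constructed a smooth non-negative invariant function on the symmetric space which, modulo $\Gamma$, is proper and has no critical points outside a compact set. The symmetric space therefore deforms onto a large sublevel set. Lacoste [La], extending [ADMS], proved that $\underline{\mathrm{gd}}\,\Gamma=\operatorname{vcd}\Gamma$. Apply Theorem B to the sublevel set. ∎

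Section 3 proves Theorem B. Section 4 treats small genus by Morse theory, including all cases with $\operatorname{vcd}\le2$. Sections 5 and 6 compute $\underline{\mathrm{cd}}$ in the remaining cases. No computer calculation is used.

## 2. Background

### 2.1. Dimensions

All discrete groups below are virtually torsion-free. We use the standard inequalities [BLN]
$$\operatorname{vcd}G\le\underline{\mathrm{cd}}\,G\le\underline{\mathrm{gd}}\,G\le\max\{3,\underline{\mathrm{cd}}\,G\}.\tag{2}$$
If $Z$ is any $G$-CW complex in which finite subgroups have contractible fixed sets, then
$$\underline{\mathrm{gd}}\,G\le\sup_\sigma\,(\dim\sigma+\underline{\mathrm{gd}}\,G_\sigma),\tag{3}$$
where $\sigma$ ranges over its cells. This follows by replacing each $G/G_\sigma\times D^k$ by $G\times_{G_\sigma}\underline EG_\sigma\times D^k$, as in [Lü, §3].

Smooth proper actions have smooth equivariant triangulations: apply [Il] to the quotient by a torsion-free normal subgroup of finite index. We always subdivide so that stabilizers fix their simplices pointwise.

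Let $X$ be a cocompact simplicial model for $\underline EG$. For a finite subgroup $F$, with normalizer $N(F)$, put
$$X^{>F}=\bigcup_{K>F}X^K,\qquad c(F)=\sup\{k:H^k_c(X^F,X^{>F})\ne0\},\qquad v(F)=\operatorname{vcd}N(F).$$
Coefficients are integral, $K$ ranges over finite subgroups, and $\sup\emptyset=-\infty$. Degrijse and Martínez-Pérez [DM, Theorem 1.1] proved
$$\underline{\mathrm{cd}}\,G=\max_Fc(F).\tag{4}$$
Since $N(F)$ acts properly and cocompactly on the contractible complex $X^F$, we have $H_c^k(X^F)=0$ for $k>v(F)$.

For $K>F$, let $(F,K)$ be the order complex of the subgroups strictly between $F$ and $K$. Put
$$h(F,K)=\sup\{p:\tilde H^{p-2}((F,K))\ne0\},\qquad h(F,F)=0,$$
with the convention $\tilde H^{-1}(\emptyset)=\mathbb Z$. Then $h(F,K)$ is at most the greatest length $p$ of a chain $F=F_0<\dots<F_p=K$. Estimates of the following kind go back to [CK]; compare also [AM].

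**Lemma 2.1.** *For every finite subgroup $F$:*

(a) $c(F)\le\dim X^F$;

(b) $c(F)\le\max\{v(F),\,1+\sup_{K>F}c(K)\}$;

(c) $c(F)\le\max_{K\ge F}\,(v(K)+h(F,K))$.

*Proof.* Part (a) is clear. For (b), filter $X^{>F}$ by the order of the stabilizer. The graded pieces of $C_c^*(X^{>F})$ are direct sums of complexes $C^*_c(X^K,X^{>K})$ with $K>F$. Now use the exact sequence of the pair $(X^F,X^{>F})$.

For (c), consider the double complex
$$E^{p,q}=\bigoplus_{F=F_0<\dots<F_p}C^q_c(X^{F_p}).$$
Its horizontal differential is the alternating sum over omission of one of the terms after $F_0$, with restriction of cochains when the last term is omitted.

A simplex $\sigma$ of $X^F$ contributes to its row the augmented cochain complex of the poset $\{K:F<K\le G_\sigma\}$. This is acyclic unless $G_\sigma=F$, in which case it is $\mathbb Z$ in degree $p=0$. So the total complex computes $H^*_c(X^F,X^{>F})$.

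Now use the finite filtration by $|F_p|$. Its graded pieces are direct sums of complexes $D^*(F,K)\otimes C_c^*(X^K)$, where $D^p(F,K)$ is free on the chains of length $p$ from $F$ to $K$. The cohomology of $D^*(F,K)$ vanishes above degree $h(F,K)$. The Künneth formula gives (c). ∎

### 2.2. Teichmüller space

Let $\chi(\Sigma)<0$. By Nielsen realization [Ke, CX], every finite $F\le\mathrm{Mod}(\Sigma)$ fixes a point of $\mathcal T(\Sigma)$. Its fixed set is the Teichmüller space of the orbifold $\Sigma/F$, which is a cell. Thus $\mathcal T(\Sigma)$ is a model for $\underline E\,\mathrm{Mod}(\Sigma)$.

We use a smooth version of the thick part (compare [JW]). Choose $\epsilon>0$ so that primitive closed geodesics of length at most $\epsilon$ are simple and pairwise disjoint. Let $\phi:(0,\infty)\to[0,\infty)$ be smooth, with $\phi'<0$ on $(0,\epsilon)$, $\phi=0$ on $[\epsilon,\infty)$, and $\phi(t)\to\infty$ as $t\to0$. Put $f=\sum_\gamma\phi(\ell_\gamma)$, where $\ell_\gamma$ is the length of $\gamma$ and the sum runs over all one-sided and two-sided simple closed geodesics.

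By Mumford's compactness theorem, $f$ is proper on moduli space. The lengths of disjoint geodesics belong to a system of Fenchel–Nielsen coordinates, so $df\ne0$ wherever $f>0$. Hence $\mathcal T(\Sigma)$ deforms onto the smooth cocompact manifold $X(\Sigma)=\{f\le1\}$.

## 3. Proof of Theorem B

We use standard PL topology [RS]. The handle argument is a homological variant of the handle trading in the $s$-cobordism theorem and in [Wal]. It needs no Whitney trick, so fixed sets of small codimension cause no difficulty.

A *free collapse* is a finite sequence of equivariant elementary collapses, each across a free orbit of PL balls. The first lemma is a form of the classical shadow construction.

**Lemma 3.1.** *Let $Y_1,Y_2,P$ be invariant cocompact subpolyhedra of a proper simplicial $\Gamma$-complex. Suppose that $Y_1$ collapses freely to $Y_2$ and that $\dim P\le d$. Then $Y_1\cup P$ deforms onto $Y_2\cup P'$, for an invariant subpolyhedron $P'$ with $\dim P'\le d$.*

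*Proof.* It suffices to treat one orbit of balls $B$, with $(B,B\cap Y_2)\cong(D\times I,D\times0)$. Replace $P$ by the closure of $P\setminus Y_1$. Then $P\cap B$ has dimension less than $d$, and so does its projection $A\subset D$.

The cylinder $D\times I$ strongly deformation retracts onto $(D\times0)\cup(A\times I)$, which contains $P\cap B$. Extend this deformation equivariantly, and by the identity elsewhere. ∎

**Proposition 3.2.** *Let $\Gamma$ act properly, cocompactly and simplicially on a contractible combinatorial manifold $Y$, possibly with boundary. Suppose that the action is free outside an invariant subcomplex $L$. Let $d\ge3$, and suppose that $H^k_c(Y,L)=0$ for all $k>d$. Then $Y$ deforms onto $L\cup P$, for an invariant subpolyhedron $P$ with $\dim P\le d$.*

*Proof.* We may assume $m=\dim Y>d$. Subdivide so that $L$ is full, and let $\lambda:Y\to[0,1]$ be the simplicial map with zero set $L$. Put
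$$R=\lambda^{-1}[0,\tfrac12],\qquad W=\lambda^{-1}[\tfrac12,1],\qquad V=\lambda^{-1}(\tfrac12).$$
The regular neighbourhood $R$ collapses freely to $L$: for the simplices $\sigma$ meeting $V$, collapse $\sigma\cap R$ from its face $\sigma\cap V$, in order of decreasing dimension. The space $W$ is a PL manifold with a free action, and $V$ is a codimension-zero submanifold of $\partial W$. By excision, $H_c^*(W,V)\cong H^*_c(Y,L)$.

We treat each of the finitely many components $\bar W$ of $W/\Gamma$ separately. Let $W_0$ be a component of its preimage, with stabilizer $\Gamma_0$. Put $V_0=V\cap W_0$, $\bar V=V_0/\Gamma_0$ and $\Lambda=\mathbb Z\Gamma_0$.

*Case $m=d+1$.* Since $H^m_c(W_0,\partial W_0)\ne0$, we have $\bar V\ne\partial\bar W$. Starting at a boundary face outside $\bar V$, collapse all $m$-simplices of a triangulation of $\bar W$ along a spanning tree of its dual graph. Lifting these collapses deforms $Y$ onto the union of $R$ and a $d$-dimensional polyhedron. Lemma 3.1 finishes this case.

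*Case $m\ge d+2$.* Choose a handle decomposition of $\bar W$ on $\bar V\times I$, ordered by index. Let $C_*$ be the handle chain complex of $(W_0,V_0)$, a finite complex of finitely generated free $\Lambda$-modules. Its dual $C^*=\mathrm{Hom}_\Lambda(C_*,\Lambda)$ computes $H^*_c(W_0,V_0)$. Therefore, with $Z=\delta C^d$, the sequence
$$0\to Z\to C^{d+1}\to\dots\to C^m\to0$$
is exact. It follows that $Z$ is finitely generated and stably free.

Introducing a cancelling pair of handles of indices $d,d+1$ adds a free summand to $Z$. So we may assume that $Z$ is free, with basis $\delta y_1,\dots,\delta y_r$ for some $y_i\in C^d$.

Let $a_j\in C_d$ be the classes of the present $d$-handles. Introduce $r$ cancelling pairs of indices $d-1,d$. Let $b_1,\dots,b_r$ be the classes of the new $d$-handles, and let $u_1,\dots,u_r$ be their dual cochains. Then $\delta u_i=0$. Extend each $y_i$ by zero on the new handles.

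Slide the old $d$-handles over the new ones so that their classes become
$$a_j'=a_j-\sum_i y_i(a_j)\,b_i .$$
To justify this, let $E$ be the level to which the $d$-handles are attached. The manifold $\bar W$ is obtained from $E\times I$ by attaching handles of index at least $d\ge3$ on one side, and of index at least $m-d+1\ge3$ on the other. Thus $E$ is connected, and $\pi_1E\cong\pi_1\bar W$ surjects onto $\Gamma_0$. The attaching spheres have codimension $m-d\ge2$ in $E$, so arcs representing any element of $\Gamma_0$ can be chosen with interiors disjoint from them. Since $2\le d\le m-2$, handle addition [RS, Chapter 6] realizes every operation $a_j\mapsto a_j\pm\gamma b_i$ with $\gamma\in\Gamma_0$.

Let $\bar W'$ consist of $\bar V\times I$, the handles of index less than $d$, and the handles with classes $a_j'$. Let $W_0'$ be its preimage in $W_0$. The annihilator of the $a_j'$ in $C^d$ has basis $u_i+y_i$. So the cochain complex of $(W_0,W_0')$ is
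$$0\to\langle u_1+y_1,\dots,u_r+y_r\rangle\to C^{d+1}\to\dots\to C^m\to0 .$$
Its first term maps isomorphically onto $Z$. It is therefore a bounded exact complex of free modules, and hence contractible. Dualizing gives $H_*(W_0,W_0')=0$.

Do this for every component, and let $W'\subset W$ be the full preimage of the submanifolds $\bar W'$. Then $H_*(Y,R\cup W')=0$. Moreover, $R\cup W'$ is simply connected, because $Y$ is obtained from it by attaching handles of index at least $3$. So the inclusion $R\cup W'\subset Y$ is a homotopy equivalence. All relative cells are freely permuted, so the usual cell-by-cell construction deforms $Y$ equivariantly onto $R\cup W'$.

Finally, each handle of $W'$ collapses to the union of its attaching region and its core, and the core has dimension at most $d$. Apply Lemma 3.1 to the handles in reverse order, then to the collar of $V$, and then to the collapse of $R$ onto $L$. ∎

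**Proof of Theorem B.** Put $d=\max\{3,\underline{\mathrm{cd}}\,G\}$ and choose a smooth equivariant triangulation of $X$. Each $X^F$ is a smoothly triangulated manifold, and hence a combinatorial manifold.

List the conjugacy classes of point stabilizers as $F_1,\dots,F_t$, with non-decreasing orders. Let $X_i$ be the subcomplex of points whose stabilizer is conjugate to some $F_j$ with $j\ge i$. Thus $X_1=X$ and $X_{t+1}=\emptyset$. We show by induction that $X$ deforms onto $X_i\cup P$, for some invariant subpolyhedron $P$ with $\dim P\le d$.

Assume this for $i$, and replace $P$ by the closure of $P\setminus X_i$. Then $\dim(P\cap X_i)<d$. Put
$$F=F_i,\qquad Y=X^F,\qquad L=X^{>F}\cup(P\cap Y).$$
For $k>d$, both outer terms of the exact sequence
$$H_c^{k-1}(L,X^{>F})\to H^k_c(Y,L)\to H^k_c(Y,X^{>F})$$
vanish, the first for dimension reasons and the second by (4). The group $N(F)/F$ acts freely on $Y\setminus L$. Proposition 3.2 therefore deforms $Y$ onto $L\cup P_1$, with $\dim P_1\le d$.

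The other translates of $Y$, and the set $X_{i+1}\cup P$, meet $Y$ only inside $L$. So the deformation extends $G$-equivariantly to a deformation of $X_i\cup P$ onto $X_{i+1}\cup P\cup GP_1$. This completes the induction, and the case $i=t+1$ is the theorem. ∎

## 4. Morse functions and small genus

### 4.1. From Morse functions to spines

**Lemma 4.1.** *Let $G$ act properly and real-analytically on a real-analytic manifold $Y$ without boundary. Let $f$ be a smooth invariant function which is bounded below, is proper on $Y/G$, and has a bounded set of critical values. Suppose that its Hessian has at most $d$ non-positive eigenvalues at each critical point. Then $Y$ has a spine of dimension at most $d$.*

*Proof.* Divide by a torsion-free normal subgroup of finite index. Since deformations lift, we may assume that $G$ is finite.

The hypotheses are open in the strong $C^2$ topology. By the density of invariant Morse functions [Was], followed by analytic approximation and averaging, we may assume that $f$ is an analytic Morse function. It has finitely many critical points.

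Near each critical point $p$ there are analytic coordinates $(u,v)$, with $G_p$ acting orthogonally on each factor, in which
$$f=f(p)-|u|^2+|v|^2,\qquad\dim u\le d.$$
Indeed, linearize the action, write $f=f(p)+\langle A(x)x,x\rangle$ by Taylor's formula, and take $(A(0)^{-1}A(x))^{1/2}x$ as the new coordinate.

We need an analogue of Lemma 3.1 for compact invariant subanalytic sets. Pairs of such sets are equivariantly triangulable: embed the quotient using invariant functions, triangulate it compatibly with the orbit types [Hi], and lift.

Suppose that a continuous equivariant subanalytic semiflow on $Y_1$ is stationary on $Y_2$ and carries $Y_1$ onto $Y_2$ in bounded time. Let $\dim P\le d$, and replace $P$ by the closure of $P\setminus Y_1$. Then $\dim(P\cap Y_1)<d$, so the forward orbit $B$ of $P\cap Y_1$ is a compact subanalytic set of dimension at most $d$. Both $Y_1$ and $Y_2\cup B$ deform onto $Y_2$. The inclusion $Y_2\cup B\subset Y_1$ is thus an equivariant homotopy equivalence, and by triangulability $Y_1$ deforms onto $Y_2\cup B$. We conclude:

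$(*)$ $Y_1\cup P$ deforms onto $Y_2\cup P'$, where $P'=B\cup P$ has dimension at most $d$.

Write $Y_{\le b}=\{f\le b\}$. For large $b$, $Y$ deforms onto $Y_{\le b}$. Given a regular value $b$, let $c$ be the largest critical value below it, and put $a=c-\epsilon$ with $\epsilon$ small. Let $Z$ be the union of $Y_{\le a}$ and the handles
$$\{|v|^2\le\epsilon,\ |u|^2\le\epsilon+|v|^2\}$$
at the critical points of level $c$, with charts chosen equivariantly.

Choose an invariant vector field $\xi$ with $\xi f<0$ on the closure of $Y_{\le b}\setminus Z$, and with $\xi|v|^2<0$ on the sides $|v|^2=\epsilon$ of the handles. One is obtained by patching $-\nabla f$ with $(u,-v)$. These are open conditions on compact sets, so we may take $\xi$ analytic.

Every trajectory starting in $Y_{\le b}$ reaches $Z$ in bounded time, and trajectories cross the frontier of $Z$ strictly inwards. The hitting time is therefore continuous and subanalytic. So $(*)$ applies to the flow stopped at $Z$.

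Next, within each handle, keep $u$ fixed and shrink $v$ radially at unit speed until $|v|^2=\max\{0,|u|^2-\epsilon\}$. This semiflow carries $Z$ onto the union of $Y_{\le a}$ and discs of dimension at most $d$, and $(*)$ applies again.

Hence $Y_{\le b}\cup P$ deforms onto some $Y_{\le a}\cup P'$ with $\dim P'\le d$. After passing all critical levels, the sublevel set is empty and we have the required spine. ∎

### 4.2. An energy on configuration spaces

Let $M$ be a closed surface of constant curvature, other than the sphere. Let $\mathrm{Conf}_n(M)$ be its space of ordered $n$-tuples of distinct points, and let $\mathfrak S_n$ be the symmetric group. Let $\mathbb K_n$ be the flat Klein bottle
$$\mathbb R^2/\langle(x,y)\mapsto(x,y+1),\ (x,y)\mapsto(x+n,-y)\rangle .$$

**Proposition 4.2.** *There is a smooth proper function $\Phi:\mathrm{Conf}_n(M)\to[0,\infty)$, invariant under $\mathrm{Isom}(M)\times\mathfrak S_n$, such that:*

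(a) *its critical set is compact;*

(b) *if $M$ is the round projective plane, a flat torus, or $\mathbb K_n$, then its Hessian has at least $n-1$ positive eigenvalues at every critical point.*

*Proof.* For $n=1$ take $\Phi=0$, so assume $n\ge2$. Let $D$ be the diameter of $M$ and fix $D'>D$. For the projective plane of curvature $1$, take $D'<\pi$. Choose a smooth non-increasing function $\eta$ with $\eta(t)=1/t$ for $0<t\le D$ and $\eta(t)=0$ for $t\ge D'$.

For a large integer $s$, put $\varphi=\eta^s$ and
$$\Phi(x)=\sum_{i<j}\ \sum_{\gamma\in\pi_1M}\varphi\big(\operatorname{dist}(\tilde x_i,\gamma\tilde x_j)\big),$$
where the $\tilde x_i$ are lifts to the universal cover. Write this as $\sum_\alpha\varphi(\ell_\alpha)$, where $\alpha=(i,j,\gamma)$ represents a geodesic segment of length $\ell_\alpha$. The number of terms with $\ell_\alpha\le D'$ is uniformly bounded. The function $\Phi$ is smooth, proper and invariant.

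Below, $C$ denotes constants independent of $s$ and $x$. For $0<\ell\le D'$,
$$|\varphi'(\ell)|\le Cs\,\eta(\ell)^{s-1}\ell^{-2},\qquad\varphi''(\ell)\ge-Cs\,\eta(\ell)^{s-1}\ell^{-3}.\tag{5}$$

(a) Suppose that the least distance $\rho=\operatorname{dist}(x_1,x_2)$ between points of $x$ is very small. For some $r\in\{\rho,3\rho,\dots,3^n\rho\}$, no $x_j$ satisfies $r<\operatorname{dist}(x_1,x_j)\le3r$. Dilate the points within distance $r$ of $x_1$, using normal coordinates at $x_1$, and keep the others fixed.

All distances within this cluster increase, because squared distance from $x_1$ is strictly convex on a small ball. The short segment from $x_1$ to $x_2$ contributes $-s\rho^{-s}$ to the derivative of $\Phi$.

Apart from the short segments within the cluster, every segment that moves has length at least $2r$, and its length changes at rate at most $2r$. By (5), these segments contribute at most $Cs(2r)^{-s}\le Cs\,2^{-s}\rho^{-s}$. So $x$ is not critical once $2^s>C$. This proves (a).

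(b) Choose a spanning tree $T$ on $x_1,\dots,x_n$ of least total length. Represent each edge $a$ by a shortest geodesic, of length $\ell_a\le D$. By minimality, every edge on the tree path from $x_i$ to $x_j$ has length at most $\operatorname{dist}(x_i,x_j)$.

Root $T$ and lift it to the universal cover, thereby choosing the $\tilde x_i$. Let $\tau_a(t)$ be the one-parameter group of translations of $\mathbb R^2$, or rotations of the sphere, that moves along the lifted edge $a$ at unit speed away from the root. For small $t=(t_a)\in\mathbb R^{n-1}$, set
$$\tilde x_i(t)=\tau_{a_1}(t_{a_1})\cdots\tau_{a_k}(t_{a_k})\,\tilde x_i,$$
where $a_1,\dots,a_k$ is the path from the root to $x_i$. Then $\ell_a(t)=\ell_a+t_a$.

*Claim.* Each $\ell_\alpha(t)$ depends only on those $t_a$ for which $\ell_a\le\ell_\alpha$.

Let $\alpha=(i,j,\gamma)$. If $\gamma$ commutes with all the $\tau_a$, then the common initial factors of $\tilde x_i(t)$ and $\tilde x_j(t)$ cancel in the distance. Only edges on the tree path from $x_i$ to $x_j$ remain, and the claim follows. This covers the projective plane, the torus, and the translations in $\pi_1\mathbb K_n$.

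Otherwise $M=\mathbb K_n$ and $\gamma$ is a glide reflection. The segment $\alpha$ and the tree path then form a loop of non-zero degree under the projection $\mathbb K_n\to\mathbb R/n\mathbb Z$. The loop has at most $n$ segments, each of length at most $\ell_\alpha$, so $\ell_\alpha\ge1$. It meets every fibre, and the fibres have length $1$. So every point of $M$ is within $\frac12+\frac12\ell_\alpha\le\ell_\alpha$ of a vertex of the loop. The graph joining pairs of the $x_i$ at distance at most $\ell_\alpha$ is therefore connected. By minimality, every edge of $T$ has length at most $\ell_\alpha$. This proves the claim.

The first two derivatives of the $\tilde x_i(t)$ at $t=0$ are uniformly bounded. So for $\ell_\alpha\le D'$, the first and second derivatives of $\ell_\alpha(t)$ are bounded by $C$ and $C/\ell_\alpha$ respectively. For $w\in\mathbb R^{n-1}$, the claim and (5) give, at $t=0$,
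$$\partial_w^2\,\varphi(\ell_\alpha)\ \ge\ -Cs\,\eta(\ell_\alpha)^{s-1}\ell_\alpha^{-3}\sum_{a:\,\ell_a\le\ell_\alpha}w_a^2\ \ge\ -Cs\sum_a\ell_a^{-s-2}w_a^2 .$$
The term of a tree edge $a$ contributes exactly $s(s+1)\ell_a^{-s-2}w_a^2$. Summing,
$$\partial_w^2\Phi\ge s(s+1-C)\sum_a\ell_a^{-s-2}w_a^2 .$$
For large $s$ this form is positive definite. At a critical point it is a pullback of the Hessian of $\Phi$, which proves (b). ∎

### 4.3. Fibres of the forgetful map

Suppose that $n\ge1$, that $\chi(\Sigma)<0$, and that $\bar\Sigma$ is not a sphere. Let $M$ be a constant curvature surface representing a point of $\mathcal T(\bar\Sigma)$. Let $Y_M$ be the fibre of $\mathcal T(\Sigma)\to\mathcal T(\bar\Sigma)$ over this point, and let $\Gamma_M\le\mathrm{Mod}(\Sigma)$ be the stabilizer of the fibre.

The conformal automorphisms of $M$ are its isometries, so
$$Y_M/\Gamma_M=\mathrm{Conf}_n(M)/(\mathrm{Isom}(M)\times\mathfrak S_n).$$
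The identity component $\mathrm{Isom}_0(M)$ acts locally freely on $\mathrm{Conf}_n(M)$, and local slices are analytic charts for $Y_M$. In particular, $\dim Y_M=2n-\dim\mathrm{Isom}(M)$. The energy $\Phi$ induces an invariant function on $Y_M$. At corresponding critical points, the two Hessians have the same number of positive eigenvalues.

Transport the marked points to $M$ by Teichmüller maps, which are affine in the flat case. These maps are unique up to $\mathrm{Isom}_0(M)$ and vary continuously. They give a $\Gamma_M$-equivariant homeomorphism
$$\mathcal T(\Sigma)\cong Y_M\times\mathcal T(\bar\Sigma).\tag{6}$$
It follows that $Y_M$ is a model for $\underline E\Gamma_M$.

**Proposition 4.3.** *Let $\chi(\Sigma)<0$. Theorem A holds when $\Sigma$ is $S_{0,n}$, $N_{1,n}$, $N_{2,n}$, $S_{1,1}$, $S_{1,2}$, $S_2$ or $N_3$. Moreover, $\underline{\mathrm{gd}}\,\Gamma_M\le n-1$ for every flat torus $M$.*

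*Proof.* For the surfaces $M$ in Proposition 4.2(b), Lemma 4.1 gives a spine of $Y_M$ of dimension at most $n+1-\dim\mathrm{Isom}(M)$. This number is $n-2$ for the projective plane, $n-1$ for a torus, and $n$ for $\mathbb K_n$.

The space $\mathcal T(N_1)$ is a point, and $\mathcal T(N_2)$ is a line on which $\mathcal N_2$ acts trivially. In both cases $\Gamma_M=\mathrm{Mod}(\Sigma)$, and $\mathcal T(\Sigma)$ deforms onto $Y_M$ by (6). This settles $N_{1,n}$ and $N_{2,n}$.

For $S_{0,n}$ we use the argument of Andreotti and Frankel [AF]. Teichmüller space is the universal cover of the moduli space $\mathcal M_{0,n}$ of $n$ ordered points on the sphere. The mapping class group acts by lifts of permutations and complex conjugation. The cross-ratios of all ordered quadruples embed $\mathcal M_{0,n}$ as a closed smooth affine variety of complex dimension $n-3$.

The sum of the squared absolute values of these cross-ratios is invariant and proper. It is semialgebraic, so it has finitely many critical values. It is strictly plurisubharmonic, so a real subspace on which its Hessian at a critical point is non-positive contains no complex line. Such a subspace has dimension at most $n-3$, and Lemma 4.1 applies.

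The central hyperelliptic involutions identify the Teichmüller spaces of $S_{1,1}$, $S_{1,2}$ and $S_2$ with those of $S_{0,4}$, $S_{0,5}$ and $S_{0,6}$, compatibly with the actions. This gives spines of dimensions $1$, $2$ and $3$.

Similarly, $N_3$ has a central hyperelliptic involution, whose quotient is a disc with mirror boundary and three cone points. Thus $\mathcal T(N_3)$ is the universal cover of $\mathrm{Conf}_3(\mathbb H^2)/\mathrm{PSL}_2(\mathbb R)$. Applying the inverse exponential map at the centre of mass of a triple identifies this quotient with
$$\{z\in\mathrm{Conf}_3(\mathbb C):z_1+z_2+z_3=0\}/\mathrm{SO}(2)\cong\mathbb R_{>0}\times\mathcal M_{0,4}.$$
The identification respects permutations and reflection. So the spine of $\mathcal M_{0,4}$ gives a one-dimensional spine of $\mathcal T(N_3)$. ∎

By (1), Proposition 4.3 covers every hyperbolic surface with $\operatorname{vcd}\mathrm{Mod}(\Sigma)\le2$.

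## 5. Closed surfaces

In this section $\Sigma$ is closed, $e=-\chi(\Sigma)>0$, $G=\mathrm{Mod}(\Sigma)$ and $X=X(\Sigma)$. Thus $\operatorname{vcd}G=2e-1$.

**Lemma 5.1.** *Put $\kappa=2$ if $\Sigma$ is orientable, and $\kappa=1$ otherwise. For every finite $F\le G$,*
$$\dim X^F\le\frac{4e}{|F|}+\kappa,\qquad v(F)\le\frac{2e}{|F|}+\frac\kappa2 .$$

*Proof.* Let the orbifold $O=\Sigma/F$ have underlying surface $S$, with $k$ cone points and $l$ corner points. If $\Sigma$ is non-orientable, then $S$ is not a sphere. So $\chi(S)\le\kappa$ in all cases. The Riemann–Hurwitz formula gives
$$e/|F|\ge-\chi(S)+k/2+l/4.\tag{7}$$
Since $\dim X^F=-3\chi(S)+2k+l$ [Th, §13.3], the first inequality follows.

The group $N(F)/F$ embeds with finite index in the mapping class group of $O$ ([Zi]; see [HST, §2.5]). Suppose that $S$ has $b_c$ boundary circles with corners and $b_m$ without. Collapse each boundary circle to a point. This gives a closed surface $\hat S$ with $p=k+b_c+b_m$ marked points. The induced homomorphism of mapping class groups has kernel virtually generated by the $b_c$ commuting boundary twists.

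Put $\theta=1$ if $\hat S$ is a sphere, and $\theta=0$ otherwise. If $p>\chi(\hat S)$, then (1) and (7) give
$$v(F)\le p-2\chi(\hat S)+\theta+b_c=k-2\chi(S)-b_m+\theta\le\frac{2e}{|F|}+\theta-\frac l2-b_m.\tag{8}$$

If $p\le\chi(\hat S)$, then hyperbolicity of $O$ forces $S$ to be a disc with $k\le1$, or an annulus or Möbius band with $k=0$. In these cases $v(F)=0$, except for an annulus with $b_c=2$. There $v(F)=1$, and (8) still holds.

Finally, if $\Sigma$ is non-orientable and $\theta=1$, then $S$ has boundary, so $l/2+b_m\ge1/2$. The second inequality follows. ∎

**Proposition 5.2.** *If $e\ge3$, then $\underline{\mathrm{cd}}\,G=2e-1$.*

*Proof.* Let $c_j$ and $v_j$ be the suprema of $c(F)$ and $v(F)$ over finite subgroups of order at least $2^j$. Lemma 2.1(b) gives $c_j\le\max\{v_j,c_{j+1}+1\}$. By (4),
$$\underline{\mathrm{cd}}\,G=c_0\le\max\{2e-1,\ v_1+1,\ v_2+2,\ c_3+3\}.$$
By Lemmas 5.1 and 2.1(a), the last three terms are at most
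$$e+2,\qquad\lfloor e/2\rfloor+3,\qquad\lfloor e/2\rfloor+\kappa+3.$$
Each is at most $2e-1$ when $e\ge4$. The same holds when $e=3$, because then $\Sigma=N_5$ and $\kappa=1$. ∎

The only closed surface still to be treated is $N_4$. We cut its Teichmüller space along the hyperelliptic locus.

**Proposition 5.3.** $\underline{\mathrm{gd}}\,\mathcal N_4=3$.

*Proof.* A point $x\in X$ determines a Riemann surface $R_x$ of genus $3$, its orientation double cover, with a fixed-point-free antiholomorphic involution $\sigma$. The stabilizer $G_x$ is the group of holomorphic automorphisms of $R_x$ commuting with $\sigma$.

*Step 1: walls.* If $R_x$ is hyperelliptic, its hyperelliptic involution is unique, so it commutes with $\sigma$ and defines an involution $r\in G$. Call $X^r$ a *wall*. By uniqueness, distinct such involutions have disjoint walls.

The involution $\sigma$ permutes the eight Weierstrass points freely. So $N_4/\langle r\rangle$ is a projective plane or a disc with mirror boundary, in either case with four cone points. Hence $\dim X^r=5$, while $\dim X=6$, and $r$ acts as a reflection.

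The stabilizer of the wall is $N(\langle r\rangle)$. Modulo $\langle r\rangle$, it embeds in $\mathcal N_{1,4}$ or in $\mathrm{Mod}(S_{0,5})$. By Proposition 4.3,
$$\underline{\mathrm{gd}}\,N(\langle r\rangle)\le2.\tag{9}$$

*Step 2: chambers.* The walls form a locally finite family of disjoint, connected, properly embedded hypersurfaces in the simply connected manifold $X$. Each wall therefore separates $X$. Call the closures of the complementary components *chambers*. The incidence graph of walls and chambers is a tree. By (2), (3) and (9), it suffices to prove $\underline{\mathrm{cd}}\,H\le3$ for the stabilizer $H$ of each chamber $Q$.

The group $H$ acts cocompactly on $Q$. If the path from $Q$ to another chamber $Q'$ crosses the walls of $r_1,\dots,r_j$ in order, map $Q'$ onto $Q$ by $r_1\cdots r_j$. These maps agree on the walls and define an $H$-equivariant retraction $X\to Q$. Hence $Q$ is a cocompact model for $\underline EH$.

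*Step 3: every finite $K\le H$ embeds in $\mathfrak S_4$.* The group $K$ fixes a point of $Q$. If that point lies on a wall, then $K$ preserves the wall and each of its sides, so it also fixes nearby points off the wall. Thus $K\le G_x$ for some $x$ with $R_x$ non-hyperelliptic.

The canonical model of $R_x$ is a smooth real plane quartic $\{q=0\}$ without real points. So $q$ is a definite form, and $K$ embeds in $\mathrm{PGL}_3(\mathbb R)\cong\mathrm{SL}_3(\mathbb R)$. After conjugation, $K\le\mathrm{SO}(3)$. It preserves $q$ up to sign, and hence preserves $q$, since $q$ is definite.

Suppose that $K$ contains a rotation of order at least $5$. Take a real coordinate $z$ along its axis and a complex coordinate $w$ on the perpendicular plane. An invariant monomial $w^a\bar w^bz^c$ of degree $4$ must have $a=b$. So $q$ is a binary quadratic form in $w\bar w$ and $z^2$, and it factors over $\mathbb C$. This contradicts smoothness.

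A finite subgroup of $\mathrm{SO}(3)$ whose elements all have order at most $4$ is cyclic of order at most $4$, dihedral of order at most $8$, $A_4$ or $\mathfrak S_4$. All of these embed in $\mathfrak S_4$.

*Step 4: the estimate.* By (4) and Lemma 2.1(c), applied to $Q$, it suffices to show that $v(K)+h(F,K)\le3$ for all finite $F\le K\le H$. Normalizers in $H$ are subgroups of normalizers in $G$. So $\operatorname{vcd}G=3$ and Lemma 5.1 give the first row of this table.

| Order of $K$ | 1 | 2 | 3, 4, 6 | 8 | 12 | 24 |
|---|---|---|---|---|---|---|
| Bound for $v(K)$ | 3 | 2 | 1 | 1 | 0 | 0 |
| Bound for $h(F,K)$ | 0 | 1 | 2 | 2 | 3 | 3 |

The second row follows from lengths of subgroup chains, except when $F=1$ and $K$ has order $8$ or $24$.

If $K$ has order $8$, it is dihedral. Its three subgroups of order $4$ all contain the centre, and each non-central involution lies in exactly one of them. So $(1,K)$ is a tree, and $h(1,K)=-\infty$.

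If $K=\mathfrak S_4$, the subgroups of orders $2,3,4,6$ span a graph in $(1,K)$. Each subgroup of order $8$ adds a cone on a tree, and $A_4$ adds a cone on a forest. So $(1,K)$ has the homotopy type of a graph, and $h(1,K)\le3$.

In every column the two bounds sum to at most $3$. Thus $\underline{\mathrm{gd}}\,G\le3$, and equality follows from (2). ∎

## 6. Punctures, and the proof of Theorem A

Propositions 4.3, 5.2 and 5.3, together with (2), give $\underline{\mathrm{gd}}\,\mathrm{Mod}(\bar\Sigma)=-2\chi(\bar\Sigma)-1$ for every closed hyperbolic surface $\bar\Sigma$. For the torus, $\mathrm{Mod}(\bar\Sigma)=\mathrm{GL}_2(\mathbb Z)$ has a tree as a model.

**Lemma 6.1.** *If $M$ is hyperbolic and $n\ge1$, then $\underline{\mathrm{gd}}\,\Gamma_M\le n+1$.*

*Proof.* Here $Y_M$ is the universal cover of $\mathrm{Conf}_n(M)$. For $n=1$ it has dimension $2$, so assume $n\ge2$. By Proposition 4.2(a), a large sublevel set of $\Phi$ in $Y_M$ is a cocompact model for $\underline E\Gamma_M$.

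The pure braid group $\pi_1\mathrm{Conf}_n(M)$ has finite index in $\Gamma_M$. By the Fadell–Neuwirth fibrations, it is an iterated extension of $\pi_1M$ by $n-1$ free groups. So $\operatorname{vcd}\Gamma_M\le n+1$.

A non-trivial finite subgroup $F\le\Gamma_M$ injects into $\mathrm{Isom}(M)$, since the full braid group of $M$ is torsion-free. Choose an element $g$ of prime order $p$ in its image. A $g$-invariant set of $n$ points consists of some number $a$ of free orbits and $n-pa$ fixed points. The fixed set of $g$ in $M$ has dimension at most $1$. So such configurations form a space of dimension at most $2a+(n-pa)\le n$. Hence $\dim Y_M^F\le n$.

Lemma 2.1(a) gives $c(F)\le n$ for $F\ne1$, and Lemma 2.1(b) then gives $c(1)\le n+1$. Since $n+1\ge3$, the lemma follows from (4) and (2). ∎

**Proof of Theorem A.** Suppose that $n\ge1$ and that $\bar\Sigma$ is a torus or is hyperbolic. Let $\mathrm{Mod}(\Sigma)$ act, through the forgetful homomorphism, on a model for $\underline E\,\mathrm{Mod}(\bar\Sigma)$ of minimal dimension. By Nielsen realization, every cell stabilizer is contained in some $\Gamma_M$. So (3), Proposition 4.3 and Lemma 6.1 give
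$$\underline{\mathrm{gd}}\,\mathrm{Mod}(\Sigma)\le\begin{cases}1+(n-1)&\text{if }\bar\Sigma\text{ is a torus},\\(-2\chi(\bar\Sigma)-1)+(n+1)&\text{if }\bar\Sigma\text{ is hyperbolic}.\end{cases}$$
In both cases the bound equals $\operatorname{vcd}\mathrm{Mod}(\Sigma)$, by (1).

Together with Sections 4 and 5, this proves $\underline{\mathrm{gd}}=\underline{\mathrm{cd}}=\operatorname{vcd}$ for $\mathrm{Mod}(\Sigma)$ whenever $\chi(\Sigma)<0$. If this number is at most $2$, Proposition 4.3 provides the spine. If it is at least $3$, Theorem B provides a spine of that dimension in $X(\Sigma)$, and $\mathcal T(\Sigma)$ deforms onto $X(\Sigma)$. ∎

For $n\ge2$, the braid group $B_n(\mathbb{RP}^2)$ is an extension of $\mathcal N_{1,n}$ by a central subgroup of order $2$. It therefore has a cocompact model of minimal dimension $n-2$. This includes the cases $n=4,5$ left open in [CJLS1].
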